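\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\it #1---}}
{\hfill$\square$\end{trivlist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\id}{{\rm id}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\title{On commuting smooth maps and the arithmeticity of homoclinic classes}
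\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f_1$, $f_2$ be commuting $C^\infty$ self-maps of an arbitrary manifold, with a common fixed point $p$ which is repelling for $f_1$. Assume that the germs $f_1^a\circ f_2^b$ accumulate on the identity, through germs having a nondegenerate fixed point at $p$. We prove that the homoclinic class of $p$ is a smooth image of a compact nilmanifold, on which $f_1$ and $f_2$ lift to endomorphisms. For analytic maps, the Poincar\'e map is invariant under a discrete, virtually nilpotent group of polynomial automorphisms. Thus the rigidity discovered by Fatou, Julia, Ritt and Dinh--Sibony depends neither on a complex structure nor on compactness. We also show that the theorem fails for germs generating a discrete group.
\end{abstract}

\section{Introduction}

Smale \cite{Smale} asked whether a typical diffeomorphism commutes with anything besides its iterates, and he stressed that the question reaches beyond hyperbolic dynamics. For non-invertible maps, one would like to describe all the solutions of
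\begin{equation}
f_1\circ f_2=f_2\circ f_1.
\end{equation}

The first answers came from holomorphic dynamics. By the work of Fatou, Julia and Ritt \cite{Fatou,Julia,Ritt}, revisited by Eremenko \cite{Eremenko}, commuting rational functions of degree at least two without a common iterate are power, Chebyshev or Latt\`es maps. In each case the Poincar\'e function at a repelling fixed point is periodic. Dinh and Sibony \cite{DS} proved that commuting endomorphisms of $\P^k$ with multiplicatively independent degrees are quotients of affine maps by a discrete group. Ji, Song and Xie \cite{JSX} extended this to polarized endomorphisms of normal projective varieties; see \cite{Kaufmann,NZ} for further results in dimension two. The proofs in \cite{DS,JSX} rest on the Green function and the equilibrium measure.

For smooth maps, rigidity is known when the maps act on a compact manifold and one of them is uniformly expanding. This goes back to Sacksteder and Johnson--Rudolph on the circle \cite{Sacksteder,JR}, and the general case is due to Spatzier and Yang \cite{SY}. They start from the nilmanifold provided by the theorem of Gromov and Shub. Without uniform hyperbolicity, Katok and Rodriguez Hertz \cite{KRH}, following \cite{KKRH}, obtain a measurable algebraic model for actions of maximal rank by diffeomorphisms with a suitable invariant measure of positive entropy.

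In this article the maps are arbitrary $C^\infty$ self-maps of a manifold $M$ of dimension $k$. They may have critical points of any kind, and $M$ need not be compact. Apart from (1), our assumptions concern only the germs at one fixed point.

Let $p$ be a common fixed point at which $f_1$ and $f_2$ are local diffeomorphisms. Assume that $p$ is \emph{repelling} for $f_1$: all eigenvalues of $Df_1(p)$ have modulus larger than $1$. A point is \emph{homoclinic} to $p$ if it belongs to an orbit $(x_j)_{j\in\Z}$ of $f_1$ along which $Df_1$ is invertible, with $x_j\to p$ as $j\to-\infty$ and $x_j=p$ for large $j$. The closure $J$ of the set of these points is the \emph{homoclinic class} of $p$. One has $J\neq\{p\}$ exactly when $p$ is a snap-back repeller \cite{Marotto}. For a rational function and a point $p$ outside the critical orbits, $J$ is the Julia set.

The role of the condition on the degrees is played by the following one.
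\begin{equation}
\parbox{0.85\textwidth}{There is a sequence $t_j$, in the group generated by the germs of $f_1$ and $f_2$ at $p$, whose jets of every order tend to those of the identity, and such that $1$ is not an eigenvalue of $Dt_j(p)$.}
\end{equation}
Here is our main result.

\begin{theorem}\label{main}
Let $f_1$, $f_2$ be commuting $C^\infty$ self-maps of $M$, and let $p$ be as above. Assume (2). Then there are a compact nilmanifold $X$ with base point $e$, commuting endomorphisms $\alpha_1$, $\alpha_2$ of $X$ with $\alpha_1$ expanding, and a $C^\infty$ map $\psi:X\to M$ such that
$$\psi(X)=J,\qquad \psi(e)=p,\qquad f_i\circ\psi=\psi\circ\alpha_i\quad(i=1,2).$$
The map $\psi$ is an immersion at $e$. In particular, the eigenvalues of $Df_i(p)$ on $D\psi(T_eX)$ are algebraic integers.
\end{theorem}

So, under (2), a single homoclinic orbit other than $p$ produces a nilmanifold of positive dimension.

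For analytic maps the rigidity extends off the homoclinic class. Let $\varphi:\R^k\to M$ be the Poincar\'e map of $f_1$ at $p$, recalled in Section 3. In the holomorphic case it is a holomorphic map on a complex vector space.

\begin{theorem}\label{analytic}
Under the assumptions of Theorem \ref{main}, suppose that $f_1$, $f_2$ are real analytic (resp.\ holomorphic). There are a discrete, virtually nilpotent group $\cA$ of polynomial (resp.\ holomorphic polynomial) automorphisms and a closed submanifold $J^*$ with the following properties.
\begin{enumerate}
\item $\varphi\circ P=\varphi$ for all $P\in\cA$.
\item $\varphi(J^*)=J$, and $\cA$ preserves $J^*$ and acts cocompactly on it.
\item Every germ of analytic diffeomorphism $\delta$ at a point of $J^*$ with $\varphi\circ\delta=\varphi$ extends to an element of $\cA$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Theorem \ref{analytic} applies to transcendental entire maps in any dimension and to real polynomial maps. By \cite[Corollaire 4.3]{DS}, condition (2) holds for the polynomial lifts of the pairs studied there, at any common fixed point which is repelling for $f_1$. We thus recover the periodicity of their Poincar\'e maps. In that setting \cite{DS} gives more: $\cA$ is affine and transitive on all the fibres of $\varphi$. We do not claim these two properties in general.
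\end{remark}

The accumulation on the identity required in (2) is automatic at conformal fixed points.

\begin{corollary}\label{conformal}
Let $f_1$, $f_2$ commute and let $p$ be as above. Suppose that $Df_1(p)$ and $Df_2(p)$ are similarities for the same scalar product. If $1$ is not an eigenvalue of $Df_1(p)^aDf_2(p)^b$ for any $(a,b)\neq(0,0)$, then the conclusion of Theorem \ref{main} holds.
\end{corollary}

In low dimension we obtain a dichotomy in the spirit of Smale's question.

\begin{corollary}\label{low}
Let $f$ be a $C^\infty$ map with a snap-back repeller $p$. Suppose that $k=1$, or that $k=2$ and the eigenvalues of $Df(p)$ are not real. Consider all the $C^\infty$ maps which commute with $f$, fix $p$ and are local diffeomorphisms at $p$. Then one of the following holds.
\begin{enumerate}
\item The germ of $f$ generates a subgroup of finite index in the group generated by their germs at $p$.
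\item There is a smooth map from the torus $\R^k/\Z^k$ onto $J$, a local diffeomorphism at $0$, through which all these maps lift to linear endomorphisms.
\end{enumerate}
\end{corollary}

\begin{example}\rm
The Chebyshev polynomials $T_2$, $T_3$ on $\R$ satisfy (2) at $p=-1/2$ after replacing $T_3$ by $T_5$, so that $p$ is fixed by both. Here $J=[-1,1]$, $X$ is a circle and $\psi$ is a shifted cosine. Hence $\psi$ need not be injective or immersive everywhere.
\end{example}

\begin{example}\rm
The dilations $(x,y,z)\mapsto(dx,dy,d^2z)$ of the Heisenberg group, for $d=2,3$, induce commuting endomorphisms of the Heisenberg nilmanifold which satisfy (2). Hence $X$ need not be a torus.
\end{example}

Suppose now that the two germs are linear and diagonal, with entries $\lambda_j>1$ and $\mu_j>1$. If the vectors $(\log\lambda_j)$ and $(\log\mu_j)$ are proportional, then either the germs have a common iterate or (2) holds. In the remaining case the germs generate a discrete group, and there is no rigidity.

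\begin{theorem}\label{sharp}
Let $A$, $B$ be diagonal matrices with entries $\lambda_j>1$, $\mu_j>1$, such that $(\log\lambda_j)$ and $(\log\mu_j)$ are linearly independent. There are commuting $C^\infty$ self-maps $f_1$, $f_2$ of $\R^k$, equal to $A$ and $B$ near $0$, for which $J\neq\{0\}$.
\end{theorem}

If the $\lambda_j$ are transcendental, the conclusion of Theorem \ref{main} fails for these maps, even when each pair $\lambda_j$, $\mu_j$ is multiplicatively independent. So the discrete case needs a global assumption, such as the uniform expansion in \cite{SY}. Neither that theorem nor ours contains the other.

\medskip
Let us describe the proof. As in \cite{Eremenko,DS}, we pass to the Poincar\'e map and consider the closure $H$ of the group generated by the two normal forms. In place of a Green function we use the local diffeomorphisms which permute the fibres of $\varphi$. We call them deck maps. Conjugating $H$ by deck maps gives a family of local vector fields.

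The first step is to show that these fields span a Lie algebra of finite dimension. Otherwise we could construct more inverse branches of an iterate than there is room for. The branches are distinguished by their nonlinear jets. This is related to the dual iterated function system used on the line by B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}.

The second step produces a nilpotent ideal. We use the Zassenhaus argument, renormalized by the expanding map at each commutator; compare Ghys \cite{Ghys} and Loray--Rebelo \cite{LR}. In the third step the local deck maps are assembled into a lattice. Since smooth maps have no unique continuation, periods are propagated from one scale to the next, in a way reminiscent of Krebs's proof of Cobham's theorem \cite{Krebs}.

\section{Germs of smooth maps}

This section recalls the normal form of a repelling germ and of the germs commuting with it.

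Let $p$ be a repelling fixed point of $f$ and put $V=T_pM\simeq\R^k$. Split $V$ according to the moduli of the eigenvalues of $Df(p)$, and take adapted coordinates $x_1,\dots,x_k$. Let $e^{w_j}>1$ be the modulus attached to $x_j$. The \emph{degree} of a monomial $x^a$ is $\langle a,w\rangle$. The \emph{weight} of the vector field $x^a\partial_j$ is $w_j-\langle a,w\rangle$. Only finitely many monomial fields have weight above a given bound, and fields of weight $\leq0$ vanish at $0$.

Let $\cP$ be the set of polynomial maps $P$ with $DP(0)$ invertible, whose $j$-th component involves only monomials of degree $\leq w_j$. Let $\cR\subset\cP$ consist of those for which all these degrees equal $w_j$. These are finite-dimensional Lie groups of polynomial automorphisms with constant Jacobian, see \cite{GK}. The group $\cP$ contains the translations, and its Lie algebra $\fp$ is spanned by the fields of weight $\geq0$. The elements of $\cR$ commute with the dilations $(x_j)\mapsto(e^{sw_j}x_j)$, so they preserve degrees and weights.

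By Sternberg's theorem \cite{Sternberg}, there is a chart at $p$ in which $f$ is an element $A$ of $\cR$ with linear part $Df(p)$. By the Poincar\'e--Dulac theorem, the chart can be taken analytic or holomorphic if $f$ is. The nonlinear terms of $A$ raise the order of vanishing. Hence the eigenvalues of $u\mapsto u\circ A$ on polynomials of degree $w$, and those of $A_*$ on fields of weight $w$, have modulus $e^w$.

\begin{lemma}\label{germs}
\begin{enumerate}
\item A finite-dimensional $A_*$-invariant space of formal vector fields consists of polynomial fields and is graded by weight.
\item Let $r\geq1$. Let $A'\in\cR$ act on polynomials of degree $w$ with eigenvalues of modulus $e^{rw}$, for all $w$. Then every formal diffeomorphism $\eta$ fixing $0$ with $\eta A^r=A'\eta$ is in $\cR$.
\item If a smooth vector field $R$ is flat at $0$, then $A^m_*R\to0$ with all derivatives, uniformly on compact sets, faster than any exponential.
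\item Every germ of smooth diffeomorphism fixing $0$ and commuting with $A$ is in $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
A generalized eigenvector of $A_*$ whose eigenvalue has modulus $e^w$ has no component of weight other than $w$. This gives 1. If $u$ is homogeneous of degree $w$, the series $u\circ\eta\circ A^{rm}=u\circ A'^m\circ\eta$ span a finite-dimensional space on which $A^r$ has eigenvalues of modulus $e^{rw}$. So $u\circ\eta$ is homogeneous of degree $w$, which gives 2.

The coefficients of $A^{\pm m}$ grow at most exponentially, and $A^{-m}\to0$ exponentially on compact sets. This gives 3. For 4, we may assume by 2 that $\eta-\id$ is flat. The same estimate then gives $\eta=A^m\eta A^{-m}\to\id$ near $0$.
\end{proof}

\section{Poincar\'e maps}

Here we fix the setting of Sections 4 to 6 and introduce deck maps.

The inverse of the normalizing chart extends to a smooth map $\varphi:V\to M$ by the formula $\varphi=f^m\circ\varphi\circ A^{-m}$. This is the \emph{Poincar\'e map}. It satisfies $f\varphi=\varphi A$ and $\varphi(0)=p$, and it is a local diffeomorphism at $0$.

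Let $F$ be a smooth self-map of $M$ which commutes with $f$, fixes $p$ and is a local diffeomorphism at $p$. By Lemma \ref{germs}, its germ is an element $h$ of $\cR$. The identity $F\varphi=\varphi h$ holds near $0$, and therefore on $V$, since $F$ commutes with $f$ and $h$ commutes with $A$.

We fix a commutative semigroup $\cS\subset\cR$ of such germs, containing $\id$ and $A$. For $h\in\cS$, let $F_h$ be a corresponding map, so that
\begin{equation}\label{semi}
F_h\circ\varphi=\varphi\circ h.
\end{equation}
In Theorem \ref{main}, $f=f_1$ and $\cS$ is generated by the germs of $f_1$ and $f_2$.

Let $G$ be the group generated by $\cS$, and let $H$ be its closure in $\cR$. This is an abelian Lie group. Its Lie algebra $\fh$ consists of polynomial fields of weight $0$, invariant under $H$. We write $e^Y$ for the time one map of a field $Y$. The set of $E\in\fh$ with $e^E\in G$ is dense in $\fh$. If (2) holds, then $t_j=e^{E_j}$ with $E_j\in\fh$ for large $j$. Hence (2) implies:
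\begin{equation}\label{nondeg}
\mbox{there is $E\in\fh$ such that $DE(0)$ is invertible.}
\end{equation}
We shall say explicitly when (\ref{nondeg}) is used.

Call $z\in V$ \emph{homoclinic} if, for some $m\geq0$, the map $\varphi A^m$ is a local diffeomorphism at $z$ and sends $z$ to $p$. This property is invariant under $A^{\pm1}$. An orbit of $f$ converging to $p$ in the past has the form $(\varphi(A^jz))_{j\in\Z}$. By the chain rule, the homoclinic points of $M$ are exactly the images under $\varphi$ of the homoclinic points of $V$.

A \emph{deck map of level $h\in\cS$} is a diffeomorphism $\gamma$ between open subsets of $V$ such that $\varphi h\gamma=\varphi h$.

\begin{lemma}\label{deck}
Deck maps are stable under restriction, inversion, composition and conjugation by elements of $G$. Finitely many deck maps have a common level. For every homoclinic point $z$ there is a deck map sending $0$ to $z$.
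\end{lemma}

\begin{proof}
By (\ref{semi}), a deck map of level $h$ also has level $hh'$ for every $h'\in\cS$. This gives common levels and stability under composition. If $\gamma$ has level $h$ and $t=h'h''^{-1}$, then
$$\varphi hh''\,t\gamma t^{-1}=F_{h'}\,\varphi h\gamma\,t^{-1}=F_{h'}\,\varphi h\,t^{-1}=\varphi hh''.$$
Finally, if $z$ is homoclinic, then $\varphi A^m$ is a local diffeomorphism at both $0$ and $z$, with the same value. Compose it with its local inverse at $z$.
\end{proof}

\section{Laminations of the homoclinic class}

We now transport the flows of $H$ by deck maps. We show that the resulting vector fields span a finite-dimensional Lie algebra at $0$, and we construct the leaves to which they are tangent.

Let $\cF$ be the family of local vector fields $\gamma^*E$, where $\gamma$ is a deck map and $E\in\fh$. Let $\fg$ (resp.\ $\fn$) be the span of the Taylor series at $0$ of the fields $\gamma^*E$ (resp.\ $\gamma^*E-E$), where $\gamma$ is defined near $0$. Thus $\fg=\fh+\fn$.

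\begin{proposition}\label{finite}
The space $\fn$ has finite dimension.
\end{proposition}

\begin{proof}
Put $\Delta=|\det Df(p)|$. Fix $\kappa>0$ smaller than every $w_j$ and than the absolute value of every negative weight. Suppose that the Taylor series of $q$ fields $X_i=\gamma_i^*E_i-E_i$ are linearly independent modulo $\fp$. We will show that $q\kappa\leq\log\Delta$. Choose $r$, larger than the ordinary degree of all elements of $\cP$, such that the $r$-jets of the $X_i$ are independent modulo $\fp$.

\smallskip
\emph{A space of nonlinearities.} Let $\cP_0$ be the stabilizer of $0$ in $\cP$. It is a closed subgroup of the group of $r$-jets of diffeomorphisms fixing $0$. Let $Z$ be the space of cosets $\cP_0\eta$, with base point $o$. For a local diffeomorphism $W$ at $x$, let $j(W,x)$ be the $r$-jet at $0$ of $y\mapsto W(x+y)-W(x)$, and put $\sigma(W,x)=o\cdot j(W,x)$. Then
$$\sigma(W'W,x)=\sigma(W',Wx)\cdot j(W,x).$$

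For all $x$, the jet $j(A^{-1},x)$ lies in $\cP_0$, so it fixes $o$. The space $T_oZ$ consists of the $r$-jets of fields of negative weight, and $j(A^{-1},0)$ acts on it by $A_*$. Hence we can choose a normed chart of $Z$ centred at $o$, a closed ball $O$ in this chart, and a closed ball $B\subset V$ for a suitable norm, such that
\begin{equation}\label{contract}
|z\cdot j(A^{-1},x)|\leq e^{-\kappa}|z|,\qquad |A^{-1}x|\leq e^{-\kappa}|x|\qquad(z\in O,\ x\in B).
\end{equation}
We take $B$ so small that the $\gamma_i$ are defined near $B$.

For $\tau=(t_1,\dots,t_q)$ in a small neighbourhood $T$ of the identity in $H^q$, put
$$\delta_\tau=(\gamma_1^{-1}t_1\gamma_1t_1^{-1})\circ\dots\circ(\gamma_q^{-1}t_q\gamma_qt_q^{-1}).$$
Let $B'=\frac12B$. Shrinking $T$, we may assume that $\delta_\tau$ maps $B'$ into $B$ with Jacobian at least $1/2$. We may also assume that the maps $(z,x)\mapsto z\cdot j(\delta_\tau,x)$ send $\frac12O\times B'$ into $O$ and are uniformly Lipschitz. The map $\tau\mapsto\sigma(\delta_\tau,0)$ has rank at least $q$ at the identity, because the image of its differential contains the classes of the $X_i$.

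\smallskip
\emph{Many distinct words.} Let $L$ be large and put $\psi_\tau=A^{-L}\delta_\tau:B'\to B'$. Consider a word $W=\psi_{\tau_1}\cdots\psi_{\tau_m}=W'\psi_{\tau_m}$. We have
$$\sigma(W,x)=\sigma(W',\psi_{\tau_m}x)\cdot j(A^{-L},\delta_{\tau_m}x)\cdot j(\delta_{\tau_m},x).$$
By (\ref{contract}) and induction on $m$, we get $\sigma(W,x)\in O$ for all $x\in B'$. Moreover
\begin{equation}\label{last}
|\sigma(W,x)-\sigma(\delta_{\tau_m},0)|\leq Ce^{-\kappa L}\qquad\mbox{for }x\in A^{-L}B,
\end{equation}
where $C$ depends neither on $L$ nor on the word.

Since $G$ is dense in $H$, there is a finite set $T_L\subset T\cap G^q$ with $\#T_L\geq c\,e^{q\kappa L}$, such that the points $\sigma(\delta_\tau,0)$, $\tau\in T_L$, are $3Ce^{-\kappa L}$-separated. Here $c>0$ is independent of $L$. Take letters in $T_L$. By (\ref{last}), the germ of $W$ at a point $x\in A^{-L}B$ determines $\tau_m$. It then determines the germ of $W'$ at $\psi_{\tau_m}x$, which is again a point of $A^{-L}B$. So the $(\#T_L)^m$ words of length $m$ have pairwise distinct germs at $0$.

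\smallskip
\emph{Counting volumes.} By Lemma \ref{deck}, the $\delta_\tau$ with $\tau\in T_L$ are deck maps near $B'$, with a common level $h$. Put $\Phi=\varphi hA^{Lm}$. By (\ref{semi}) and induction, $\Phi W=\varphi h$ on $B'$ for every word $W$ of length $m$.

Let $B''\subset B'$ be an open ball centred at $0$ on which $\varphi h$ is a diffeomorphism onto its image. Suppose that two words satisfy $W_1(x_1)=W_2(x_2)$ with $x_i\in B''$. Applying $\Phi$ gives $x_1=x_2$. The set where $W_1=W_2$ is closed in $B''$. It is also open, because $\Phi$ is a local diffeomorphism at each point of $W_1(B'')$. Hence $W_1=W_2$ on $B''$, and the two words coincide.

The sets $W(B'')\subset B'$ are therefore disjoint. Each $W$ is injective with Jacobian at least $(2\Delta^L)^{-m}$, so
$$(\#T_L)^m\,(2\Delta^L)^{-m}\,{\rm vol}(B'')\leq{\rm vol}(B').$$
Letting $m\to\infty$ gives $c\,e^{q\kappa L}\leq2\Delta^L$. Letting $L\to\infty$ gives $q\kappa\leq\log\Delta$.
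\end{proof}

For $x\in V$ and $r\geq0$, let $\fg^r_x$ (resp.\ $\fn^r_x$) be the span of the $r$-jets at $x$ of the fields $\gamma^*E$ (resp.\ $\gamma^*E-E$) defined near $x$.

\begin{lemma}\label{invariance}
The families $\fg^r_x$ and $\fn^r_x$ are invariant under deck maps, under $H$, and under the local flows of the fields of $\cF$. The space $\fg$ is a Lie algebra of polynomial fields, and $\fn$ is an ideal of $\fg$. Both are graded and $H$-invariant.
\end{lemma}

\begin{proof}
Invariance under a deck map $\delta$ follows from $\delta^*\gamma^*E=(\gamma\delta)^*E$. For $t\in G$ we have $t^*\gamma^*E=(t^{-1}\gamma t)^*E$, and $t^{-1}\gamma t$ is a deck map. The case $t\in H$ follows by passing to the limit, since $\fg^r_x$ and $\fn^r_x$ are closed. The local flow of $\gamma^*E$ is $\gamma^{-1}e^{sE}\gamma$, so it also preserves both families.

Differentiating in $s$, we see that a bracket of two elements of $\fg$ has its $r$-jet in $\fg^r_0$ for all $r$. Since $\fg$ has finite dimension, the bracket lies in $\fg$. In the same way $[\fg,\fn]\subset\fn$. The remaining assertions follow from Lemma \ref{germs}.
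\end{proof}

Let $s=\dim\fg^0_0$, and choose $Y_1,\dots,Y_s\in\cF$ whose values at $0$ form a basis of $\fg^0_0$. For $u\in\R^s$ in a small ball and $z$ near $0$, put
$$\theta(u,z)=e^{u_1Y_1}\cdots e^{u_sY_s}(z).$$
Then $\theta(\cdot,z)$ parametrizes an embedded disc $\Sigma_z$. Suppose that $\dim\fg^0_z=s$. By Lemma \ref{invariance}, at each point $x\in\Sigma_z$ the space $\fg^0_x$ has dimension $s$ and contains the partial derivatives of $\theta(\cdot,z)$. So it equals $T_x\Sigma_z$, and all fields of $\cF$ are tangent to $\Sigma_z$.

This applies to $\Sigma:=\Sigma_0$. Since $A$ permutes $\cF$, the germ of $\Sigma$ at $0$ is invariant under $A$. We write $Y\equiv Y'$ \emph{along} a set when $Y$ and $Y'$ have the same Taylor series, in all the variables of $V$, at each point of this set.

\begin{proposition}\label{polynomial}
Let $Y\in\cF$ be defined near $0$, and let $\overline Y\in\fg$ be its Taylor series at $0$. Then $Y\equiv\overline Y$ along a neighbourhood of $0$ in $\Sigma$. In particular, the fields of $\fg$ are tangent to $\Sigma$ near $0$.
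\end{proposition}

\begin{proof}
Choose $Z_1,\dots,Z_d\in\cF$ whose Taylor series form a basis of $\fg$, and $r_0$ such that their $r_0$-jets at $0$ are independent. For $r\geq r_0$ and $x\in\Sigma$, we have $\dim\fg^r_x=d$ by Lemma \ref{invariance}. So for $x\in\Sigma$ near $0$ we can write
$$j^r_xY=\sum c_i(x)\,j^r_xZ_i,$$
with smooth functions $c_i$ which do not depend on $r\geq r_0$. Differentiate this identity along $\Sigma$ and compare with the identity of order $r+1$. This gives $\sum dc_i\,j^r_xZ_i=0$, so the $c_i$ are constant. It is therefore enough to treat the fields $Z_i$.

Apply the above to the fields $A_*Z_i\in\cF$. We obtain an invertible matrix $Q$ with $A_*Z\equiv QZ$ along a neighbourhood $U$ of $0$ in $\Sigma$, where $Z=(Z_i)$. We may assume that $A^{-1}U\subset U$. Taking Taylor series gives $A_*\overline Z=Q\overline Z$. Hence $R=Z-\overline Z$ is flat at $0$ and satisfies $R\equiv Q^{-m}A^m_*R$ along $U$ for all $m$. By Lemma \ref{germs}, $R\equiv0$ along $U$.
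\end{proof}

\begin{lemma}\label{leaf}
Assume (\ref{nondeg}). If $z\in V$ is homoclinic, then $A^{-m}z\in\Sigma$ for large $m$.
\end{lemma}

\begin{proof}
The points $z_m=A^{-m}z$ are homoclinic and tend to $0$. By Lemmas \ref{deck} and \ref{invariance}, $\dim\fg^0_{z_m}=s$. So the field $E$ of (\ref{nondeg}) is tangent to $\Sigma_{z_m}$.

Let $\pi$ be a linear projection of $V$ onto $T_0\Sigma$. The invertible map $DE(0)$ preserves $T_0\Sigma$, so $u\mapsto\pi E(\theta(u,0))$ has a nondegenerate zero at $u=0$. Hence $\pi E(\theta(u_m,z_m))=0$ for some $u_m\to0$. Since $\pi$ is injective on the tangent space of $\Sigma_{z_m}$ at this point, $E$ itself vanishes there. As $0$ is an isolated zero of $E$, we get $\theta(u_m,z_m)=0$. Thus $z_m$ is obtained from $0$ by following the fields $Y_i$ for short times, and it lies in $\Sigma$.
\end{proof}

\section{Periods and the group $\Gamma$}

This section is devoted to the following theorem, which does not require (\ref{nondeg}).

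\begin{theorem}\label{periods}
There are a simply connected nilpotent subgroup $N_+$ of $\cP$, generated by fields of positive weight, and a relatively compact abelian subgroup $K$ of $\cR$ centralizing $N_+$, both normalized by $H$. There is also a subgroup $\Gamma$ of $N_+K=N_+\times K$. They have the following properties.
\begin{enumerate}
\item The map $n\mapsto n(0)$ is a proper embedding of $N_+$ into $V$. Its image $J^*$ coincides with $\Sigma$ near $0$.
\item $\Gamma$ projects isomorphically onto a lattice of $N_+$, and $h\Gamma h^{-1}\subset\Gamma$ for all $h\in\cS$.
\item $\varphi\circ P\equiv\varphi$ along $J^*$ for all $P\in\Gamma$.
\end{enumerate}
\end{theorem}

Let $N$ be the simply connected Lie group of $\fn$. We choose the sign of the bracket so that $N$ acts locally on the left on $V$, with $\exp Y$ acting by $e^Y$. Elements of $N$ close to $1$ are identified with the corresponding analytic maps on a fixed neighbourhood of $0$. Let $\alpha$ be the automorphism of $N$ induced by $A_*$, so that $\alpha(P)=APA^{-1}$.

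We say that a local diffeomorphism $P$ is an \emph{$h$-period} at $x$ if $\varphi hP\equiv\varphi h$ at $x$. The following facts will be used constantly.
\begin{itemize}
\item[(a)] Compositions and inverses of $h$-periods are $h$-periods at the corresponding points. An $h$-period is an $hh'$-period for all $h'\in\cS$.
\item[(b)] If $P$ is an $h$-period at $x$, then $APA^{-1}$ is an $h$-period at $Ax$.
\item[(c)] There is a neighbourhood of $0$, depending only on $h$, such that an analytic $h$-period at $0$ which sends $0$ into this neighbourhood is the identity.
\end{itemize}
Indeed, (a) and (b) follow from (\ref{semi}), and (c) holds because $\varphi h$ is a local diffeomorphism at $0$.

\begin{lemma}\label{dense}
There are a disc $U_1\subset\Sigma$ around $0$ and a neighbourhood of $1$ in $N$ in which the following set is dense: the set of $P$ such that, for some $h\in\cS$, both $P$ and $P^{-1}$ are $h$-periods along $U_1$.
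\end{lemma}

\begin{proof}
Let $\gamma$ be a deck map near $0$, and let $E\in\fh$ be small. By Proposition \ref{polynomial}, along a fixed neighbourhood of $0$ in $\Sigma$ we have
$$\gamma^{-1}e^E\gamma e^{-E}=e^{\gamma^*E}e^{-E}\equiv e^{\overline{\gamma^*E}}e^{-E}=:P_\gamma(E).$$
We used here that the jets of a flow along a trajectory depend only on the jets of the field along it. Since $\fn$ is an ideal, $P_\gamma(E)\in N$. The differential of $P_\gamma$ at $0$ is $E\mapsto\overline{\gamma^*E}-E$.

For suitable $\gamma_1,\dots,\gamma_q$, the map $(E_i)\mapsto P_{\gamma_1}(E_1)\cdots P_{\gamma_q}(E_q)$ is thus a submersion from $\fh^q$ to $N$ at $0$. When all the $e^{E_i}$ are in $G$, this product agrees with a deck map along a fixed neighbourhood of $0$ in $\Sigma$. Such tuples are dense. We take for $U_1$ a smaller disc.
\end{proof}

Shrink $U_1$ so that the fields of $\fg$ are tangent to $\Sigma$ near $\overline U_1$, and so that the sets $A^{-m}U_1$ stay in $\Sigma$. Fix discs $U_3\Subset U_2\Subset U_1$ around $0$. Until the end of the proof of Theorem \ref{periods} we replace $A$ by one of its powers, so that
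\begin{equation}\label{gain}
U_1\subset AU_3.
\end{equation}

\begin{proposition}\label{nilpotent}
The Lie algebra $\fn$ is nilpotent.
\end{proposition}

\begin{proof}
Let $\fz$ be the union of the upper central series of $\fn$, and suppose that $\fz\neq\fn$. Then $\fz$ is $\alpha$-invariant and $\fn/\fz$ has trivial centre. By Lemma \ref{dense}, there is a finite set $D\subset N$, as close to $1$ as we wish, whose logarithms span $\fn$ and whose elements are $h$-periods along $U_1$ for a common $h$.

If $b$ is close to $1$ and $\log b\notin\fz$, then $\log[a,b]\notin\fz$ for some $a\in D$. Otherwise ${\rm Ad}\,b$ would act trivially on $\fn/\fz$, and $\log b$ would be central modulo $\fz$.

Start with $c_0\in D$ such that $\log c_0\notin\fz$. Define $c_{j+1}=[a_j,\alpha(c_j)]$, choosing $a_j\in D$ so that $\log c_{j+1}\notin\fz$. We have $|\log c_{j+1}|\leq C|\log a_j||\log c_j|$. So if $D$ is close enough to $1$, then $|\log c_{j+1}|\leq\frac12|\log c_j|$.

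Suppose that $c_j$ is an $h$-period along $U_3$. By (b) and (\ref{gain}), $\alpha(c_j)$ is an $h$-period along $U_1$. By (a), $c_{j+1}$ is an $h$-period along $U_3$. Thus the $c_j$ are nontrivial $h$-periods at $0$ which tend to $1$. This contradicts (c).
\end{proof}

To pass from local periods to a lattice, we need to write small elements as words which stay small.

\begin{lemma}\label{words}
Let $N$ be a simply connected nilpotent Lie group and $\Omega$ a neighbourhood of $1$. There is a neighbourhood $\Omega'$ of $1$ with the following property. Let $\Lambda$ be generated by a symmetric set $D\subset\Omega'$ whose logarithms span the Lie algebra. Then $N=\Omega\Lambda$, and every element of $\Lambda\cap\Omega'$ is a word $a_\ell\cdots a_1$ in $D$ whose partial products $a_j\cdots a_1$ all lie in $\Omega$.
\end{lemma}

\begin{proof}
We allow $\Lambda$ to be an abstract group with a homomorphism to $N$; all conditions then bear on the images. We assume that both groups are nilpotent of class at most $c$, and argue by induction on $c$. The case $c=0$ is trivial. Below, ``small'' means bounded by a quantity which tends to $0$ as $\Omega'$ shrinks, independently of $D$.

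Let $C$ and $\Lambda_C$ be the $c$-th terms of the lower central series of $N$ and $\Lambda$. They are central. We view $C$ as a normed vector space of dimension $\nu$. The group $\Lambda_C$ is generated by the $c$-fold commutators of elements of $D$. These are words of bounded length. Their images span $C$ and have norm at most some small $\eta$. So the image of $\Lambda_C$ is $\nu\eta$-dense in $C$. With the induction hypothesis for $\Lambda/\Lambda_C\to N/C$, this gives $N=\Omega\Lambda$.

By Steinitz's lemma \cite{GS}, vectors of norm at most $\rho$ in $C$ with zero sum can be ordered so that all partial sums have norm at most $\nu\rho$. Hence every $z\in\Lambda_C$ is a product of the above commutators and their inverses, with partial products of norm at most $2\nu\max(\eta,|z|)$. So a small element of $\Lambda_C$ is a word in $D$ with small partial products.

Choose a continuous map $\zeta:N\to C$ with $\zeta(1)=0$ and $\zeta(zn)=z+\zeta(n)$ for $z\in C$. Let $\gamma\in\Lambda$ have its image in $\Omega'$. By induction, $\gamma$ is congruent modulo $\Lambda_C$ to a word whose partial products are small in $N/C$. After each letter, insert an element of $\Lambda_C$ which brings $|\zeta|$ of the partial product back to at most $\nu\eta$. Each letter is small and is applied to a small element, so the inserted elements are small. We obtain a word with small partial products, equal to $z\gamma$ with $z\in\Lambda_C$ small. It remains to append $z^{-1}$.
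\end{proof}

Take $\Omega$ so small that $\Omega U_3\subset U_2$ and $\Omega U_2\subset U_1$. Let $\Omega'\subset\Omega$ be a symmetric neighbourhood given by Lemma \ref{words}. Let $\Omega''$ be a symmetric neighbourhood of $1$ with
$$(\Omega'')^3\subset\Omega',\qquad\alpha\big((\Omega'')^3\big)\subset\Omega',\qquad\Omega''(0)\subset A^{-1}U_3.$$
For $h\in\cS$, let $D_h$ be the set of $a\in\Omega'$ such that $a^{\pm1}$ are $h$-periods along $U_1$. By Lemmas \ref{dense} and \ref{words}, we can fix $h$ such that $\log D_h$ spans $\fn$ and the group $\Gamma_1$ generated by $D_h$ satisfies $N=\Omega''\Gamma_1$.

\begin{lemma}\label{lattice}
The group $\Gamma_1$ is a lattice of $N$, and $\alpha(\Gamma_1)\subset\Gamma_1$. Let $u$ be a piecewise smooth path in $N$ from $1$ to an element of $\Gamma_1$. Suppose that the local action can be continued along $u$ from a point $x$, with a trajectory contained in $U_3$. Then the resulting germ is an $h$-period at $x$.
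\end{lemma}

\begin{proof}
By Lemma \ref{words} and (a), the elements of $\Gamma_1\cap\Omega'$ are $h$-periods along $U_2$. So $\Gamma_1$ is discrete by (c). It is cocompact by construction.

Subdivide $u$ so that $u(s_{i+1})u(s_i)^{-1}\in\Omega''$. Write $u(s_i)=\omega_i^{-1}g_i$ with $\omega_i\in\Omega''$ and $g_i\in\Gamma_1$, taking $\omega_i=1$ at both ends. Then
$$g_{i+1}g_i^{-1}=\omega_{i+1}\,u(s_{i+1})u(s_i)^{-1}\,\omega_i^{-1}\in\Gamma_1\cap(\Omega'')^3.$$
The germ obtained along $u$ is the composition of these elements, applied at points of $\Omega''U_3\subset U_2$. It is therefore an $h$-period at $x$.

The same subdivision, applied to an arbitrary path, shows that $\Gamma_1$ is generated by $\Gamma_1\cap(\Omega'')^3$. For $c$ in this set, $\alpha(c)\in\Omega'$. By (b) and (\ref{gain}), $\alpha(c)^{\pm1}$ are $h$-periods along $U_1$. So $\alpha(c)\in D_h$.
\end{proof}

\begin{proposition}\label{split}
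We have $\fn=\fn_+\oplus\fk$, where $\fn_+$ is the part of positive weight and $\fk$ is the set of fields of $\fn$ vanishing at $0$. The subalgebra $\fk$ is central and of weight $0$. It generates a relatively compact subgroup $K$ of $\cR$.
\end{proposition}

\begin{proof}
Let $Y\in\fk$. Translations of a compact nilmanifold are distal, so all their points are recurrent \cite{AGH}. Hence there are $s_j\to\infty$ and $\varepsilon_j\to1$ in $N$ such that $\varepsilon_j\exp(s_jY)\in\Gamma_1$. Apply Lemma \ref{lattice} at $x=0$, to the path $\exp(sY)$ followed by a short path. It shows that $\varepsilon_j\circ e^{s_jY}$ is an $h$-period at $0$. By (c), it is the identity for large $j$. So the jets of $e^{s_jY}$ at $0$ tend to those of the identity.

The space $\fk$ is $A_*$-invariant, hence graded. Suppose that $Y\in\fk$ is homogeneous of nonzero weight. It shifts degrees by a fixed amount, so it acts nilpotently on the $r$-jets of functions at $0$. The $r$-jet of $e^{sY}$ is then polynomial in $s$. Being bounded along $s_j$, it is constant, and $Y=0$. So $\fk$ has weight $0$. As it contains all fields of $\fn$ of weight $\leq0$, we get $\fn=\fn_+\oplus\fk$.

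For $Y\in\fk$, the one-parameter subgroup $e^{sY}$ of $\cR$ returns close to the identity for large $s$. It is therefore relatively compact. Then ${\rm ad}\,Y$ is semisimple on $\fn$. It is also nilpotent, so it vanishes.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{periods}]
Since $\fn\subset\fp$, the group $N=N_+\times\exp\fk$ acts on all of $V$ through $\cP$, where $N_+=\exp\fn_+$. The groups $N_+$ and $K$ are normalized by $H$.

The map $n\mapsto n(0)$ is an immersion of $N_+$ at $1$. It commutes with the dilations, which are expanding on both $N_+$ and $V$. So it is a proper embedding. Its image $J^*$ is invariant under $H$ and is fixed pointwise by $K$. We have $\fn_+(0)=\fg^0_0=T_0\Sigma$, and the fields of $\fn$ are tangent to $\Sigma$ near $0$. Hence $J^*$ and $\Sigma$ coincide near $0$. By invariance under $A$, the sets $A^mU_3$ form an increasing open cover of $J^*$.

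We prove the following by induction on $m$:
\begin{center}
if $\gamma\in\Gamma_1$ and $x,\gamma x\in A^mU_3$, then $\gamma$ is an $h$-period at $x$.
\end{center}
Let $m=0$. The group $N_+$ acts simply transitively on $J^*$, and $\exp\fk$ is connected and acts trivially on it. So a path from $x$ to $\gamma x$ in $U_3$ lifts to a path from $1$ to $\gamma$ in $N$. We conclude by Lemma \ref{lattice}.

Assume the assertion for $m$, and let $x\in A^{m+1}U_3$. Put $x'=A^{-m-1}x$. Since $N=\Omega''\Gamma_1$, there is $\gamma'\in\Gamma_1$ with $\gamma'x'\in\Omega''(0)\subset A^{-1}U_3$. By the case $m=0$ and (b), the element $\gamma_1=\alpha^{m+1}(\gamma')$ of $\Gamma_1$ is an $h$-period at $x$, and $\gamma_1x\in A^mU_3$. Choose $\gamma_2$ in the same way for the point $\gamma x$. By the induction hypothesis, $\gamma_2\gamma\gamma_1^{-1}$ is an $h$-period at $\gamma_1x$. So $\gamma$ is an $h$-period at $x$.

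Thus all elements of $\Gamma_1$ are $h$-periods along $J^*$. Define
$$\Gamma=\{P\in N_+K:\ \varphi P\equiv\varphi\mbox{ along }J^*\}.$$
This is a group. By (\ref{semi}), $h'\Gamma h'^{-1}\subset\Gamma$ for all $h'\in\cS$. It contains $hPh^{-1}$ for all $P\in\Gamma_1$, so its projection to $N_+$ is cocompact. By (c), this projection is injective and has discrete image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We argue for a general semigroup $\cS$ satisfying (\ref{nondeg}). Let $\Gamma_+$ be the projection of $\Gamma$ to $N_+$. Put
$$X=\Gamma_+\backslash N_+,\qquad\psi(\Gamma_+n)=\varphi(n(0)).$$
The map $\psi$ is well defined and smooth by Theorem \ref{periods}, and it is an immersion at $e$. For $h\in\cS$, conjugation by $h$ induces an endomorphism $\alpha_h$ of $X$, and $F_h\psi=\psi\alpha_h$ by (\ref{semi}). These endomorphisms commute, and $\alpha_A$ is expanding because $\fn_+$ has positive weights. The differential of $\alpha_h$ maps the lattice of $\fn_+$ spanned by $\log\Gamma_+$ into itself \cite[Chapter II]{Raghunathan}. Its eigenvalues are therefore algebraic integers.

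The points $A^{-m}P(0)$, with $P\in\Gamma$ and $m\geq0$, are homoclinic and dense in $J^*$. So $\psi(X)\subset J$. By Lemma \ref{leaf}, all homoclinic points of $V$ lie in $J^*$. Since $\psi(X)$ is compact, $J\subset\psi(X)$.
\end{proof}

\begin{remark}\rm
Condition (\ref{nondeg}) was used only for the inclusion $J\subset\psi(X)$. Without it, we still have $\dim X>0$ as soon as some field of $\fh$ does not vanish at some homoclinic point. Indeed, $\fg^0_0\neq0$ in that case, by Lemma \ref{deck}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{conformal}]
All the $w_j$ are equal, so $\cR$ is the linear group. The group $G$ is isomorphic to $\Z^2$ and lies in $\R_+^*\times{\rm O}(k)$. Hence it is not discrete, and (2) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{low}]
Again $\cR$ is the linear group. The centralizer of $A$ in $\cR$ is $\R^*$ or $\C^*$, so the germs of the maps considered form a commutative semigroup $\cS$. If $G$ is discrete, then $A$ generates a subgroup of finite index, because it generates a cocompact subgroup of $\R^*$ or $\C^*$.

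Otherwise $\fh\neq0$, and (\ref{nondeg}) holds. As $J\neq\{p\}$, we have $\dim X>0$. The space $T_0J^*$ is invariant under $A$, so $\dim X=k$. A nilmanifold of dimension at most $2$ is a torus.
\end{proof}

\section{Analytic maps and the group $\cA$}

In the analytic case the elements of $\Gamma$ are global symmetries of $\varphi$. It remains to show that every local symmetry is polynomial.

\begin{proof}[Proof of Theorem \ref{analytic}]
Put $\cA=\{P\in\cP:\ \varphi P=\varphi\}$. As $\varphi$ is analytic, $\Gamma\subset\cA$. Since $\varphi$ is a local diffeomorphism at $0$, the group $\cA$ is discrete and the stabilizer of $0$ in $\cA$ is trivial. For the same reason, its elements are holomorphic when $\varphi$ is.

Let $\Lambda$ be the set of points of $\varphi^{-1}(p)$ at which $\varphi$ is a local diffeomorphism. These are isolated points of an analytic set, so $\Lambda$ is locally finite. It is invariant under $\cA$, and $A\Lambda\subset\Lambda$. Its points are homoclinic, so $\Lambda\subset J^*$. Hence $\Lambda$ is a finite union of $\Gamma$-orbits, and $\Gamma$ has finite index in $\cA$. Moreover $\cA$ permutes the homoclinic points, so it preserves their closure $J^*$. This proves 1 and 2.

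Let $\gamma$ be a germ of diffeomorphism at $0$ with $\varphi\gamma=\varphi$. Such a germ is analytic and is determined by the point $\gamma(0)\in\Lambda$. The germs $\gamma_j=A^j\gamma A^{-j}$, $j\geq0$, satisfy the same equation. So there are $j\geq0$, $r\geq1$ and $P\in\Gamma$ with $\gamma_{j+r}=P\gamma_j$.

Choose $n\in N_+$ with $n(0)=\gamma_j(0)$, and put $\eta=n^{-1}\gamma_j$. Then
$$A^r\eta A^{-r}=\xi\eta,\qquad\mbox{where }\xi=(A^rn^{-1}A^{-r})Pn.$$
The element $\xi$ of $N_+K$ fixes $0$, so it lies in $K$. Put $A'=\xi^{-1}A^r$, so that $\eta A^r=A'\eta$. We have $A'^m\in KA^{rm}$ for all $m\in\Z$, and $K$ is bounded. Hence $A'$ satisfies the assumption of Lemma \ref{germs}, part 2, and $\eta\in\cR$. So $\gamma\in\cP$, and $\gamma\in\cA$ by analytic continuation.

Finally, let $\delta$ be as in 3, defined on a connected open set. This set contains a point $A^{-m}P(0)$ with $P\in\Gamma$. Then $A^m\delta A^{-m}P$ is a germ at $0$ which preserves $\varphi$, so it belongs to $\cA$. Therefore $\delta\in\cP$, and $\delta\in\cA$.
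\end{proof}

\section{Commuting maps with a discrete group of germs}

We prove Theorem \ref{sharp}. The idea is to build the Poincar\'e map first, by pushing a family of disjoint balls back over the origin.

Let $\cS=\{A^aB^b:\ a,b\geq0\}$, and let $G$ be the group it generates. By assumption, $G$ is discrete in the group of positive diagonal matrices. Let $v=(1,\dots,1)$, and let $D$ be the closed ball of centre $v$ and small radius $\epsilon$. Put $Q=\{x:\ x_j\leq1+\epsilon\mbox{ for all }j\}$.

If $h\in G$ and $hD$ meets $Q$, then all entries of $h$ are at most $(1+\epsilon)/(1-\epsilon)$. If moreover $\det h\geq1$, then $h$ is close to the identity. So, for small $\epsilon$,
\begin{equation}\label{descent}
hD\cap Q\neq\emptyset\quad\Longrightarrow\quad h=\id\ \mbox{ or }\ \det h<1.
\end{equation}
In particular, the balls $hD$ with $h\in G$ are pairwise disjoint. Those with $h\in\cS$ tend to infinity.

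Let $0\leq\chi\leq1$ be a smooth function with compact support in the interior of $D$, equal to $1$ near $v$. Put $\rho(x)=x-\chi(x)v$ and $\rho_h=h\rho h^{-1}$. Then $\rho(D)\subset Q$. Also $\rho(D)\supset D$, because $\rho$ is the identity on $\partial D$.

For $T\subset\cS$, define $\varphi_T:\R^k\to\R^k$ by the following rules.
\begin{itemize}
\item If $z$ lies in no ball $hD$ with $h\in T$, then $\varphi_T(z)=z$.
\item If $z\in hD$ with $h\in T$, and $\rho_h(z)\in hD$, then $\varphi_T(z)=\rho_h(z)$.
\item If $z\in hD$ with $h\in T$, and $\rho_h(z)\notin hD$, then $\varphi_T(z)=\varphi_T(\rho_h(z))$.
\end{itemize}
By (\ref{descent}), the determinant decreases at each passage to a new ball, so the process stops. Equivalently, $\varphi_T$ is obtained by applying the maps $\rho_h$, $h\in T$, in decreasing order of determinant. Only finitely many of them matter on a given compact set, so $\varphi_T$ is smooth.

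Put $\varphi=\varphi_{\cS}$. This map is surjective, since $\rho_h(hD)\supset hD$. It is the identity near $0$ and near the boundary of each ball $hD$.

Let $C$ be $A$ or $B$. Define $\Phi_C$ to be $\varphi$ on the balls $hD$ with $h\in\cS\setminus C\cS$, and the identity elsewhere. This is a smooth map. The process defining $\varphi_{C\cS}$ agrees with the one defining $\varphi$, except that it stops on reaching one of these balls. Hence $\varphi=\Phi_C\circ\varphi_{C\cS}$. We also have $C\varphi C^{-1}=\varphi_{C\cS}$. So $F_C=\Phi_C\circ C$ satisfies
$$F_C\circ\varphi=\Phi_C\circ\varphi_{C\cS}\circ C=\varphi\circ C.$$

Since $\varphi$ is surjective and $AB=BA$, the maps $f_1=F_A$ and $f_2=F_B$ commute. They equal $A$ and $B$ near $0$, and $\varphi$ is the Poincar\'e map of $f_1$. Finally, $\varphi(x)=x-v$ near $v$. So $\varphi(A^{-1}v)=A^{-1}v$ is a homoclinic point different from $0$. \hfill$\square$

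\end{document}
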